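# Filtration-consistent nonlinear expectations as backward stochastic differential equations, without domination

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a monotone, cash-additive, time-consistent nonlinear expectation $(\rho_t)$ on an arbitrary filtered probability space. We ask whether $Y_t=\rho_t(\xi)$ solves a backward stochastic differential equation
$$Y_t=\xi+\int_{(t,T]}dG_s(M)-\int_{(t,T]}dM_s,\qquad 0\le t\le T,$$
whose drift $G(M)$ depends locally on the martingale $M$. The known answers require convexity, or a comparison of $\rho$ with an equation chosen in advance. We need neither. The representation holds whenever $\rho_0$ is continuous and strictly increasing, uniformly on bounded sets. In a Brownian filtration, $\rho$ is then a $g$-expectation with a continuous generator. The representation also holds whenever $\rho_0$ is strictly increasing and Lipschitz on $L^2$. In that case the generator is Lipschitz with respect to a predictable nondecreasing process, which in general is random and discontinuous.

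## 1 Introduction

A backward stochastic differential equation (BSDE) with a comparison principle defines a time-consistent nonlinear expectation, called a $g$-expectation. The converse problem is whether every sufficiently regular nonlinear expectation arises in this way. It was raised by Coquet, Hu, Mémin and Peng [6]. They solved it in a Brownian filtration, assuming that the expectation is *dominated* by the one with generator $\mu|z|$.

Later work changes the dominating equation; see Peng [14], Royer [15], Hu, Ma, Peng and Yao [10], and Zheng and Li [18]. Zheng [17] uses, in the Brownian case, either a locally Lipschitz domination or an absolute continuity condition. The most general filtrations are reached by Cohen [4], who assumes that $L^2$ is separable and that $\rho$ is dominated by a BSDE integrated against a *deterministic* measure. Delbaen, Peng and Rosazza Gianin [7] need no domination, but use convexity and a Brownian filtration. To our knowledge, the problem without domination and without convexity has remained open even for Brownian motion.

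We solve it, in any filtration, under either of two assumptions on the single functional $\rho_0$. The first is that, for uniformly bounded sequences $\xi_n\ge\eta_n$,
$$\mathbb E[\xi_n-\eta_n]\to0\quad\Longleftrightarrow\quad\rho_0(\xi_n)-\rho_0(\eta_n)\to0.\tag{U}$$
If $\rho_0$ is the expectation under a probability $\mathbb Q$, then (U) says that $\mathbb Q\sim\mathbb P$. Theorem 5.1, which assumes (U), is thus a nonlinear Girsanov theorem. The second assumption is that, for some constant $L$ and all bounded $\xi,\eta$,
$$|\rho_0(\xi)-\rho_0(\eta)|\le L\,\|\xi-\eta\|_{L^2}.\tag{L}$$
Under (L), Theorem 5.3 constructs from $\rho$ a predictable nondecreasing process with respect to which the generator is Lipschitz.

Our tool comes from Bandini [1], who solves BSDEs whose generator is integrated against a predictable process $A$ with jumps (for deterministic $A$, see Cohen and Elliott [5]). Her proof rests on an exact identity for $|Y|^2$ weighted by a Doléans-Dade exponential. The jumps of the drift enter this identity with a favourable sign, so the Lipschitz constant in $z$ is unrestricted. This matters here because the jumps of the drift are dictated by $\rho$ and cannot be assumed small. We use the identity to prove that $\rho_t(\xi)$ is a semimartingale, and to construct a drift for every martingale. We then use it in reverse, to recover $A$ from a weight.

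Three other ideas are borrowed. Deducing the semimartingale property from the absence of free lunches follows Delbaen and Schachermayer [8]. The weight in Theorem 5.3 is a nonlinear analogue of the opportunity process of Černý and Kallsen [2], and leads to a version of Schweizer's structure condition [16]. Generators acting on martingales appear in Liang, Lyons and Qian [13].

Section 2 fixes the notation. Section 3 defines the equation and proves the energy identity (Lemma 3.3). Section 4 studies nonlinear martingales under (U). Section 5 contains the two representation theorems and compares them with earlier results.

## 2 Preliminaries

Let $T<\infty$, and let $(\Omega,\mathcal F,(\mathcal F_t),\mathbb P)$ satisfy the usual conditions, with $\mathcal F_0$ trivial. Processes are constant after $T$, and $\inf\emptyset=\infty$. We write $\mathbb E_t=\mathbb E[\,\cdot\,|\mathcal F_t]$, $L^\infty_t=L^\infty(\mathcal F_t)$ and $\mathbb D=(\mathbb Q\cap[0,T])\cup\{T\}$. The stochastic integral is denoted by $H\cdot X$.

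Let $\mathcal M$ be the space of locally bounded local martingales null at $0$. Let $\mathcal V$ be the space of càdlàg predictable processes of finite variation null at $0$, and let $V(B)$ be the variation process of $B\in\mathcal V$. A *clock* is a nondecreasing element of $\mathcal V$.

We use the following facts from [11, Chapter I].

- Elements of $\mathcal V$ are locally bounded, and have predictable Hahn decompositions and predictable densities.
- A semimartingale with jumps bounded by $R$ is uniquely of the form $Y_0+M-B$, with $M\in\mathcal M$ and $B\in\mathcal V$. Moreover $|\Delta B|\le R$ and $|\Delta M|\le2R$.
- By Lenglart's inequality, if $\langle M^n\rangle_T$ is bounded in probability, or tends to $0$ in probability, then so does $\sup_t|M^n_t|$.

**Definition 2.1.** A *nonlinear expectation* is a family of maps $\rho_t:L^\infty_T\to L^\infty_t$, $t\in[0,T]$, with $\rho_t(0)=0$, such that:

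1. $\xi\ge\eta$ implies $\rho_t(\xi)\ge\rho_t(\eta)$, and if in addition $\rho_0(\xi)=\rho_0(\eta)$, then $\xi=\eta$;
2. $\rho_t(\xi+\zeta)=\rho_t(\xi)+\zeta$ for $\zeta\in L^\infty_t$;
3. $\rho_s\circ\rho_t=\rho_s$ for $s\le t$;
4. $\rho_0$ is continuous along uniformly bounded a.s. convergent sequences.

Given property 1, each of (U) and (L) implies property 4. Properties 1 and 2 give
$$|\xi-\eta|\le\zeta\in L^\infty_t\quad\Longrightarrow\quad|\rho_t(\xi)-\rho_t(\eta)|\le\zeta.\tag{2.1}$$
In particular $\rho_t$ is *local*: if $\xi=\eta$ on $F\in\mathcal F_t$, then $\rho_t(\xi)=\rho_t(\eta)$ on $F$. Hence, for a stopping time $\tau$ and $\xi\in L^\infty(\mathcal F_\tau)$, we have $\rho_t(\xi)=\xi$ on $\{\tau\le t\}$.

Every $\rho_t$ is continuous for bounded convergence in probability. Indeed, if $\xi_n\downarrow\xi$, then $\rho_t(\xi_n)\downarrow\eta\ge\rho_t(\xi)$ and $\rho_0(\eta)=\rho_0(\xi)$, so $\eta=\rho_t(\xi)$. Increasing sequences are treated in the same way. The general case follows by passing to subsequences and using $\sup_{k\ge n}\xi_k$ and $\inf_{k\ge n}\xi_k$.

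A *$\rho$-martingale* is a process $Y_t=\rho_t(\xi)$ with $\xi\in L^\infty_T$. It is bounded. Let $Y,\bar Y$ be $\rho$-martingales, and let $H$ be the indicator of a finite union of sets $F\times(s,t]$ with $F\in\mathcal F_s$. By locality and properties 2 and 3,
$$H\cdot Y+(1-H)\cdot\bar Y\ \text{ is a $\rho$-martingale.}\tag{2.2}$$

**Remark 2.2.** (i) A $\rho$-martingale $Y$ which a.s. has one-sided limits along $\mathbb D$ has a càdlàg version. Indeed, for $t_n\downarrow t$ in $\mathbb D$, we have $Y_t=\rho_t(Y_{t_n})\to\rho_t(Y_{t+})=Y_{t+}$.

(ii) Assume (U), and let $\xi_n,\eta_n$ be uniformly bounded with $\rho_0(\xi_n)=\rho_0(\eta_n)$. Then
$$\mathbb E(\xi_n-\eta_n)^-\to0\quad\Longleftrightarrow\quad\mathbb E(\xi_n-\eta_n)^+\to0.\tag{2.3}$$
By (U), both sides are equivalent to $\rho_0(\xi_n\vee\eta_n)-\rho_0(\xi_n)\to0$.

## 3 The backward stochastic differential equation

**Definition 3.1.** A *generator* is a map $G:\mathcal M\to\mathcal V$ such that $G(1_\Gamma\cdot M)=1_\Gamma\cdot G(M)$ for every predictable set $\Gamma$. It is *Lipschitz with respect to a clock $A$* if $G(M)=g(M)\cdot A$, where
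$$|g(M)-g(\bar M)|^2\,dA\le d\langle M-\bar M\rangle,\qquad M,\bar M\in\mathcal M.$$
We say that $G$ *generates* $\rho$ if, for every $\xi\in L^\infty_T$, the equation
$$Y_t=\xi+\int_{(t,T]}dG_s(M)-\int_{(t,T]}dM_s,\qquad0\le t\le T,\tag{3.1}$$
has exactly one solution $(Y,M)$ with $Y$ bounded and $M\in\mathcal M$, and this solution satisfies $Y_t=\rho_t(\xi)$.

**Remark 3.2.** (i) If $1_\Gamma\cdot\langle M\rangle=0$, then $1_\Gamma\cdot G(M)=G(0)=0$. Hence $dG(M)\ll d\langle M\rangle$.

(ii) At most one generator generates $\rho$. Indeed, $M-G(M)$, stopped so as to be bounded, solves (3.1) and is therefore a $\rho$-martingale. It then solves the equation of any other generator of $\rho$, and canonical decompositions are unique.

The next lemma extends the identity of [1, Lemma 3.3] to semimartingale weights. The superscript $p$ denotes the compensator.

**Lemma 3.3.** *Let $X=X_0+M-B$ and $w=w_0+N+\alpha$, with $M,N\in\mathcal M$ and $B,\alpha\in\mathcal V$. Set $\hat X=X_--\Delta B$. The predictable finite variation part of $wX^2$ has differential*
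$$\hat X^2\,d\alpha+2\hat X\big(d\langle N,M\rangle-w_-\,dB\big)+d(w\cdot[M])^p-w_-\,d[B].\tag{3.2}$$
*For $w=1$, this equals*
$$d\langle M\rangle+d[B]-2X_-\,dB.\tag{3.3}$$
*If $B=b\cdot A$ for a clock $A$, and $w=\mathcal E(A)$ is the Doléans-Dade exponential of $A$, it equals*
$$w_-(\hat X-b)^2\,dA+w\,\big(d\langle M\rangle-b^2\,dA\big).\tag{3.4}$$

*Proof.* Itô's formula gives $d(X^2)=2\hat X\,dM+d[M]-(2\hat X+\Delta B)\,dB$. Insert this in
$$d(wX^2)=w_-\,d(X^2)+X_-^2\,dw+d[w,X^2].$$
Since $[w,B]=\Delta B\cdot w$ and $X_-^2-(2\hat X+\Delta B)\Delta B=\hat X^2$, we obtain
$$d(wX^2)=\hat X^2dw+2\hat X\big(d[w,M]+w_-dM-w_-dB\big)+w\,d[M]-w_-d[B].$$
As $[\alpha,M]$ is a local martingale, (3.2) follows, and (3.3) is a special case. For (3.4), use $N=0$, $d\alpha=w_-dA$, $d[B]=b^2\Delta A\,dA$ and $w=w_-(1+\Delta A)$. ∎

## 4 Nonlinear martingales

Throughout this section $\rho$ satisfies (U). The time set in the next lemma is either $[0,T]$ or a finite grid. An adapted càdlàg process $X$ is called *fair* if $\rho_0(X_\tau-X_\sigma)=0$ for all stopping times $\sigma\le\tau$ such that $X^\tau-X^\sigma$ is bounded. By (2.2), on a grid, the integral of a predictable indicator against a $\rho$-martingale is fair.

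**Lemma 4.1.** *For $R\ge1$ and $\varepsilon>0$, there is $\kappa>0$ with the following property. Let $X=N+D$ or $X=N-D$ be fair, where $D$ is adapted and nondecreasing, $D_0=0$, and the jumps of $N$ and $D$ are bounded by $R$. Let $K\ge1/\kappa$. Suppose that either $|N|\le R$, or $N$ is a martingale with $\mathbb E\langle N\rangle_T\le\kappa K$. Then $\mathbb P(D_T\ge K)\le\varepsilon$.*

*Proof.* Take $\kappa\le1/(4R)$. Put $\sigma_0=0$ and $\sigma_{j+1}=\inf\{t>\sigma_j:D_t-D_{\sigma_j}\ge3R\}$. With $k=\lfloor K/(4R)\rfloor$, we have $\{D_T\ge K\}\subset\{\sigma_k<\infty\}$. Let
$$F_j=\{\sigma_j<\infty=\sigma_{j+1}\}\cup\Big\{\sup_{\sigma_j\le t\le\sigma_{j+1}}|N_t-N_{\sigma_j}|>2R\Big\}.$$
Under either hypothesis, $\sum_j\mathbb P(F_j)\le1+\kappa K$; in the martingale case this is Doob's inequality. Hence $\mathbb P(F_j)\le16R\kappa$ for some $j<k$.

For this $j$, set $\tau=\sigma_{j+1}\wedge\inf\{t>\sigma_j:|N_t-N_{\sigma_j}|>2R\}$ and $\xi=X_\tau-X_{\sigma_j}$. Then $|\xi|\le7R$ and $\rho_0(\xi)=0$. Suppose $X=N+D$. Outside $F_j$ we have $\xi\ge0$, and $\xi\ge1$ if moreover $\sigma_k<\infty$. Therefore
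$$\mathbb E\xi^-\le112R^2\kappa,\qquad\mathbb E\xi^+\ge\mathbb P(\sigma_k<\infty)-16R\kappa.$$
By (2.3), $\mathbb P(\sigma_k<\infty)\le\varepsilon$ once $\kappa$ is small in terms of $R$, $\varepsilon$ and $\rho_0$. If $X=N-D$, exchange $\xi^+$ and $\xi^-$. ∎

**Lemma 4.2.** *Every $\rho$-martingale has a càdlàg version, which is a semimartingale.*

*Proof.* Let $Y$ be a $\rho$-martingale, and choose $R\ge1$ with $4|Y|\le R$.

*Regularity.* On a finite grid, let $H$ be the indicator of the periods during which $Y$ is making an upcrossing of $[a,b]$. Then $H\cdot Y=N+D$, where $D$ adds up the gains of the completed upcrossings and $N$ is the gain of the current one. Since $|N|\le R/2$, Lemma 4.1 bounds the number of upcrossings in probability, uniformly in the grid. Remark 2.2(i) therefore applies.

*Semimartingale property.* Fix $\varepsilon>0$, take $\kappa$ from Lemma 4.1, and put $\delta=\kappa/8$. On a finite grid, write the Doob decomposition $Y=Y_0+M-B$. Let $\theta_0=0$, and let $\theta_{j+1}$ be the first grid time after $\theta_j$ at which $|Y-Y_{\theta_j}|>\delta$. Since $Y$ is càdlàg, there is an integer $J$, independent of the grid, with $\mathbb P(\theta_J<\infty)\le\varepsilon$.

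Set $\sigma=\theta_J\wedge\inf\{t:V_t(B)\ge2K\}$. Apply (3.3), in the filtration of the grid, to $Y-Y_{\theta_j}$ on each interval $(\theta_j\wedge\sigma,\theta_{j+1}\wedge\sigma]$. Dropping the term $[B]$, we find
$$\mathbb E\langle M\rangle_\sigma\le JR^2+2\delta(2K+R)\le\kappa K$$
for a large $K\ge1/\kappa$, independent of the grid. Lemma 4.1, applied to $1_{\{\Delta B>0\}}\cdot Y^\sigma$ and $1_{\{\Delta B<0\}}\cdot Y^\sigma$, gives $\mathbb P(V_\sigma(B)\ge2K)\le2\varepsilon$. Hence $\mathbb P(\sigma<\infty)\le3\varepsilon$.

For $H$ predictable on the grid with $|H|\le1$, we have $|(H\cdot B)_\sigma|\le2K+R$ and $\mathbb E(H\cdot M)_\sigma^2\le\kappa K$. So the variables $(H\cdot Y)_T$ are bounded in probability, uniformly over all grids and all such $H$. By the Bichteler–Dellacherie theorem [9, VIII.80], a càdlàg adapted process with this property is a semimartingale. ∎

A stopped $\rho$-martingale is a $\rho$-martingale. This follows from (2.2) for finitely valued stopping times, and by continuity in general. We call $Y$ a *local $\rho$-martingale* if $Y^{\tau_n}$ is a $\rho$-martingale for some stopping times $\tau_n\uparrow\infty$. By continuity, a bounded local $\rho$-martingale is a $\rho$-martingale.

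**Lemma 4.3.** *(i) Let $Y^n$ be local $\rho$-martingales null at $0$, with uniformly bounded jumps, converging uniformly in probability to $Y$. Then $Y$ is a local $\rho$-martingale.*

*(ii) If $Y,\bar Y$ are local $\rho$-martingales and $\Gamma$ is predictable, then $1_\Gamma\cdot Y+1_{\Gamma^c}\cdot\bar Y$ is a local $\rho$-martingale. In particular, local $\rho$-martingales are fair.*

*Proof.* (i) Along a subsequence, the convergence is a.s. uniform. Stop all the processes at $\inf\{t:\sup_n|Y^n_t|>k\}$. They become uniformly bounded $\rho$-martingales, and the continuity of $\rho_t$ applies.

(ii) We may assume that $Y$ and $\bar Y$ are bounded. By (2.2), the claim holds on an algebra generating the predictable $\sigma$-field. By (i) and dominated convergence for stochastic integrals, the sets for which it holds form a monotone class. Fairness follows by taking $\Gamma=(\sigma,\tau]$ and $\bar Y=0$. ∎

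**Lemma 4.4.** *Let $Y^n=M^n-B^n$ and $\bar Y^n=\bar M^n-\bar B^n$ be local $\rho$-martingales null at $0$, with $|\Delta M^n|,|\Delta\bar M^n|\le R$. Suppose that $\langle M^n\rangle_T$ is bounded in probability. Then:*

*(i) $|\Delta B^n|\le R$;*

*(ii) $V_T(B^n)$ is bounded in probability;*

*(iii) if $\langle M^n-\bar M^n\rangle_T\to0$ in probability, then $V_T(B^n-\bar B^n)\to0$ in probability.*

*Proof.* (i) For $\Gamma=\{\Delta B^n>R\}$, the local $\rho$-martingale $1_\Gamma\cdot Y^n$ is a sum of strictly negative jumps. By strict monotonicity it vanishes, so $\Gamma$ is evanescent. The set $\{\Delta B^n<-R\}$ is treated in the same way.

(ii) Stop when $\langle M^n\rangle$ reaches a large level. Then apply Lemma 4.1 to $1_\Gamma\cdot Y^n$ and $1_{\Gamma^c}\cdot Y^n$, where $(\Gamma,\Gamma^c)$ is a predictable Hahn decomposition for $B^n$.

(iii) Choose a predictable set $\Gamma_n$ such that $D^n=1_{\Gamma_n}\cdot(B^n-\bar B^n)$ is the positive variation of $B^n-\bar B^n$. Put $X^n=1_{\Gamma_n}\cdot Y^n$ and $\bar X^n=1_{\Gamma_n}\cdot\bar Y^n$. Let $\sigma_n$ be the first time at which $|X^n|$ or $|\bar X^n|$ exceeds $k$. By (ii), applied to both sequences, $\sup_n\mathbb P(\sigma_n<\infty)\to0$ as $k\to\infty$.

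For fixed $k$, the variables $X^n_{\sigma_n}$ and $\bar X^n_{\sigma_n}$ are uniformly bounded, and $\rho_0$ vanishes on both. Moreover
$$\bar X^n_{\sigma_n}-X^n_{\sigma_n}=D^n_{\sigma_n}+\big(1_{\Gamma_n}\cdot(\bar M^n-M^n)\big)_{\sigma_n},$$
and the last term tends to $0$ in probability. By (2.3), so does $D^n_{\sigma_n}$. Hence $D^n_T\to0$ in probability. The negative variation is symmetric. ∎

## 5 Main results

**Theorem 5.1.** *Every nonlinear expectation satisfying (U) is generated by a unique generator $G$.*

*This generator is continuous in the following sense. Suppose that $M^n,\bar M^n\in\mathcal M$ have uniformly bounded jumps, that $\langle M^n\rangle_T$ is bounded in probability, and that $\langle M^n-\bar M^n\rangle_T\to0$ in probability. Then $V_T(G(M^n)-G(\bar M^n))\to0$ in probability.*

*Proof.* By Lemma 4.4(iii) and localization, each $M\in\mathcal M$ admits at most one $B\in\mathcal V$ such that $M-B$ is a local $\rho$-martingale. Suppose that such a $B$ always exists, and call it $G(M)$. Then $G$ is a generator by Lemma 4.3(ii), and it is continuous by Lemma 4.4(iii). By Lemma 4.2, $\rho_\cdot(\xi)$ solves (3.1). Any bounded solution of (3.1) is a bounded local $\rho$-martingale, and so equals $\rho_\cdot(\xi)$.

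It remains to construct $B$. By localization and uniqueness, we may assume that $|M|\le R$ and $\langle M\rangle_T\le R$. For $\varepsilon>0$, put $\tau_0=0$ and
$$\tau_{i+1}=\inf\{t>\tau_i:\langle M\rangle_t-\langle M\rangle_{\tau_i}\ge\varepsilon\}.$$
These times are predictable, and $\tau_i=\infty$ for $i>R/\varepsilon$. Let $\Gamma$ be the union of the graphs of the $\tau_i$, $i\ge1$, and put $M'=1_{\Gamma^c}\cdot M$. On each interval $[\tau_i,\tau_{i+1}]$, we have $|M'-M'_{\tau_i}|\le2R$, and $\langle M'\rangle$ increases by at most $\varepsilon$.

*The drift on $\Gamma$.* For $i\ge1$, let $\eta=\Delta M_{\tau_i}1_{\{\tau_i<\infty\}}$ and $U=\rho_\cdot(\eta)$. Integrating the indicator of the graph of $\tau_i$ against $U$ gives the local $\rho$-martingale $(\eta-U_{\tau_i-})1_{[\tau_i,\infty)}$. Its martingale part is $\eta1_{[\tau_i,\infty)}$. Pasting these processes, we obtain a local $\rho$-martingale with martingale part $1_\Gamma\cdot M$.

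*An approximation outside $\Gamma$.* Let $Y^i=\rho_\cdot(M'_{\tau_{i+1}}-M'_{\tau_i})$. The process
$$Y'=\sum_i1_{(\tau_i,\tau_{i+1}]}\cdot Y^i$$
is a local $\rho$-martingale with jumps bounded by $4R$. Write $Y'=(M'+N)-B'$, with $N\in\mathcal M$ and $B'\in\mathcal V$. We claim that $\langle N\rangle_T\to0$ in probability as $\varepsilon\to0$.

On $[\tau_i,\tau_{i+1}]$, define $X^i=Y^i-(M'-M'_{\tau_i})$. Then $dX^i=dN-dB'$, $|X^i|\le4R$ and $X^i_{\tau_{i+1}}=0$. Let $X=X^i$ on $[\tau_i,\tau_{i+1})$.

Fix $\delta>0$. Let $\sigma=\inf\{t:X_t>\delta\}$, and let $\sigma'$ be the first $\tau_i$ strictly after $\sigma$. By fairness, $\rho_0$ vanishes on
$$Y'_{\sigma'}-Y'_\sigma=(M'_{\sigma'}-M'_\sigma)-X_\sigma1_{\{\sigma<\infty\}},$$
which is bounded by $4R$. The term in parentheses has second moment at most $\varepsilon$, and $X_\sigma\ge\delta$ on $\{\sigma<\infty\}$. By (2.3), $\mathbb P(\sigma<\infty)\to0$. The same argument applies to $-X$. Thus $X^*:=\sup_t|X_t|\to0$ in probability, and hence in $L^2$.

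Now let $\theta$ be the first time at which $\langle N\rangle\ge1$ or $V(B')\ge k$. Apply (3.3) to each $X^i$, sum over $i$, and drop $[B']$. Since $X^i_{\tau_{i+1}}=0$, we get
$$\mathbb E\langle N\rangle_\theta\le\mathbb E(X^*)^2+2(k+4R)\,\mathbb EX^*\longrightarrow0.$$
Up to the time at which $\langle N\rangle$ reaches $1$, the bracket $\langle M'+N\rangle$ is bounded uniformly in $\varepsilon$. By Lemma 4.4(ii), $\mathbb P(V_\theta(B')\ge k)$ is therefore small for large $k$, uniformly in $\varepsilon$. This proves the claim.

*Passage to the limit.* Paste the first construction on $\Gamma$ with $Y'$ on $\Gamma^c$. This gives local $\rho$-martingales $M^\varepsilon-B^\varepsilon$ with uniformly bounded jumps and $M^\varepsilon-M=1_{\Gamma^c}\cdot N$. By Lemma 4.4(iii), $B^\varepsilon$ is Cauchy for convergence of the total variation in probability. It therefore converges to some $B\in\mathcal V$. By Lemma 4.3(i), $M-B$ is a local $\rho$-martingale. ∎

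**Corollary 5.2.** *Let the filtration be generated by a $d$-dimensional Brownian motion $W$, and let $\rho$ satisfy (U). There is a predictable function $f(\omega,t,z)$, continuous in $z$ and with $f(t,0)=0$, such that for every bounded $\xi$, $\rho_t(\xi)$ is the unique bounded solution of*
$$Y_t=\xi+\int_t^Tf(s,Z_s)\,ds-\int_t^TZ_s\,dW_s.$$

*Proof.* By Remark 3.2(i), $G(Z\cdot W)=\int g_s(Z)\,ds$ for a predictable process $g(Z)$. Put $f(t,z)=g_t(z)$ for constants $z\in\mathbb Q^d$. By Definition 3.1, $g(Z)=f(\cdot,Z)$ whenever $Z$ takes values in $\mathbb Q^d$.

Fix $R$. Let $o_k(t)$ be the supremum of $1\wedge|f(t,z)-f(t,\bar z)|$ over rational $z,\bar z$ of norm at most $R$ with $|z-\bar z|\le1/k$. Choose predictable $Z^k,\bar Z^k$, with values among such pairs, that attain at least $o_k/2$. The continuity of $G$ gives $\int_0^To_k\,dt\to0$ in probability. Since $o_k$ is nonincreasing in $k$, it tends to $0$ for $d\mathbb P\,dt$-almost every $(\omega,t)$.

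Hence $f(t,\cdot)$ extends continuously to $\mathbb R^d$; we set $f=0$ on the exceptional null set. Approximating any $Z$ uniformly by $\mathbb Q^d$-valued processes gives $g(Z)=f(\cdot,Z)$. ∎

The next theorem does not assume (U).

**Theorem 5.3.** *(i) Every nonlinear expectation satisfying (L) is generated by a unique generator, and this generator is Lipschitz with respect to some clock $A$.*

*(ii) Conversely, let $\rho$ be generated by a generator that is Lipschitz with respect to $A$. If $\tau$ is a stopping time with $A_\tau$ bounded, then*
$$|\rho_0(\xi)-\rho_0(\eta)|^2\le\mathbb E\big[\mathcal E(A)_\tau|\xi-\eta|^2\big],\qquad\xi,\eta\in L^\infty(\mathcal F_\tau).$$
*Thus (L) is necessary after localization.*

*Proof.* Suppose that $X$ is the difference of two bounded solutions of (3.1), for a generator that is Lipschitz with respect to $A$. By (3.4),
$$\mathcal E(A)X^2\ \text{ is a local submartingale,}\tag{5.1}$$
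whatever the size of the jumps of $A$. Stopped at $\tau$, it is bounded. This proves (ii). We now prove (i).

*The weight.* Consider the pairs $\xi,\eta\in L^\infty_T$ with $\Delta:=\rho_t(\xi)-\rho_t(\eta)>0$ a.s. Let $v_t$ be the essential infimum of the ratios
$$r=\mathbb E_t(\xi-\eta)^2/\Delta^2.$$
By locality, these ratios form a downward directed family. The pair $(1,0)$ shows that $v_t\le1$, and (L) gives $v_0\ge L^{-2}$. Again by locality,
$$v_t\,(\rho_t(\xi)-\rho_t(\eta))^2\le\mathbb E_t(\xi-\eta)^2\qquad\text{for all }\xi,\eta\in L^\infty_T.\tag{5.2}$$
We claim that, for $s\le t$ and $\zeta,h\in L^\infty_t$,
$$v_s\,\big(\rho_s(\zeta+h)-\rho_s(\zeta)\big)^2\le\mathbb E_s[v_th^2].\tag{5.3}$$

Fix a pair at time $t$ with $r\le1$, and write $\xi_\theta=\eta+\theta(\xi-\eta)$. Suppose first that $h=J\Delta$, where $J$ is $\mathcal F_t$-measurable, bounded and integer valued. Let $n$ be a common multiple of the nonzero values of $J$.

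On $\{J\ne0\}$, divide $[0,1]$ into intervals of length $|J|/n$. Run through them $|J|$ times, oriented according to the sign of $J$. This defines finitely valued $\mathcal F_t$-measurable endpoints $\theta_i,\theta_i'$, for $1\le i\le n$, with $\theta_i'-\theta_i=J/n$. On $\{J=0\}$, take all the endpoints equal to $0$. By locality, the variables $h_i=\rho_t(\xi_{\theta_i'})-\rho_t(\xi_{\theta_i})$ sum to $h$.

For any $\zeta'\in L^\infty_t$, put $c=\zeta'-\rho_t(\xi_{\theta_i})$. Then
$$\rho_s(\zeta')=\rho_s(\xi_{\theta_i}+c),\qquad\rho_s(\zeta'+h_i)=\rho_s(\xi_{\theta'_i}+c).$$
By (5.2) at time $s$,
$$\sqrt{v_s}\,|\rho_s(\zeta'+h_i)-\rho_s(\zeta')|\le\frac1n\big(\mathbb E_s[J^2(\xi-\eta)^2]\big)^{1/2}=\frac1n\big(\mathbb E_s[rh^2]\big)^{1/2}.$$
Summing these $n$ inequalities along the path from $\zeta$ to $\zeta+h$ gives (5.3) with $r$ in place of $v_t$.

For general $h$, cut the segment from $\eta$ to $\xi$ into $m$ equal parts. Keep, for each $\omega$, a part on which $\rho_t$ increases most. The ratio does not increase, and the new $\Delta$ is at most $\|\xi-\eta\|_\infty/m$ by (2.1). We can therefore approximate $h$ in probability by variables $J\Delta$ as above, with $|J\Delta|\le|h|$. The continuity of $\rho_s$ extends the bound to $h$. Letting $r\downarrow v_t$ along a sequence proves (5.3).

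Consequently, for all $\rho$-martingales $Y,\bar Y$ and all $y\in\mathbb R$,
$$v\,(Y-\bar Y+y)^2\ \text{ is a submartingale.}\tag{5.4}$$

*Positivity and regularity.* On a finite grid containing $0$ and $T$, let $\sigma$ be the first time at which $v\le1/n$, and let $F=\{\sigma<\infty\}$. Apply (5.4) to $Y=\rho_\cdot(1_F)$, with $\bar Y=0$ and $y=0$, and stop at $\sigma\wedge T$. This gives $\rho_0(1_F)^2\le L^2/n$. Let the grids increase to $\mathbb D$, and then let $n\to\infty$. Strict monotonicity yields $\inf_{\mathbb D}v>0$ a.s.

The process $v$ is a submartingale, by (5.4), and
$$Y=\frac{v(Y+1)^2-v(Y-1)^2}{4v}.$$
Hence every $\rho$-martingale has one-sided limits along $\mathbb D$, and so has a càdlàg version. Replace $v$ by its right limit, which preserves (5.4). The same formula then shows that $Y$ is a semimartingale.

*The clock.* Let $v=v_0+N+\alpha$ be the Doob–Meyer decomposition. Define
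$$A=2v_-^{-2}\cdot(\alpha+\langle N\rangle).$$
This is a clock, since $\inf_tv_t>0$ a.s.

Let $X=X_0+M-B$ be the difference of two $\rho$-martingales. Apply (3.2) to $X+y$, with $w=v$. We have $v\le1$, and the last term of (3.2) is nonpositive. So (5.4) gives
$$(\hat X+y)^2\,d\alpha+2(\hat X+y)\big(d\langle N,M\rangle-v_-\,dB\big)+d\langle M\rangle\ge0,\qquad y\in\mathbb Q.$$
Denote by a dot the densities with respect to a clock that dominates all these processes. The discriminant of the quadratic form gives
$$\big|\dot{\langle N,M\rangle}-v_-\dot B\big|^2\le\dot\alpha\,\dot{\langle M\rangle}.$$
Together with the Kunita–Watanabe inequality, this yields $\dot B^2\le\dot A\,\dot{\langle M\rangle}$. In other words,
$$B=b\cdot A,\qquad b^2\,dA\le d\langle M\rangle.\tag{5.5}$$

*The generator.* For $M\in\mathcal M$, let $|M|_A^2$ be the predictable density of the absolutely continuous part of $d\langle M\rangle$ with respect to $dA$. The quantity $|\cdot|_A$ satisfies the triangle inequality $d\mathbb P\,dA$-a.e. Following McShane's extension formula, set
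$$g(M)=\operatorname*{ess\,inf}\big\{\bar b+|M-\bar M|_A\big\},$$
where the infimum runs over all $\rho$-martingales $\bar Y_0+\bar M-\bar b\cdot A$.

By (5.5), $g(\bar M)=\bar b$ for each of these processes, and in particular $g(0)=0$. Moreover $|g(M)-g(M')|\le|M-M'|_A$ for all $M,M'\in\mathcal M$. This inequality implies $g(1_\Gamma\cdot M)=1_\Gamma\,g(M)$. Thus $G(M)=g(M)\cdot A$ is a generator, it is Lipschitz with respect to $A$, and $\rho_\cdot(\xi)$ solves (3.1).

Let $Y$ be any bounded solution with terminal value $\xi$. Choose $\tau_n\uparrow\infty$ with $A_{\tau_n}$ bounded. The processes $Y^{\tau_n}$ and $\rho_\cdot(Y_{\tau_n})$ both solve (3.1) with terminal value $Y_{\tau_n}$, and they agree from $\tau_n$ on. By (5.1), they coincide. Letting $n\to\infty$ gives $Y_t=\rho_t(\xi)$. ∎

**Remark 5.4.** (i) The dominated expectations of [4, 6, 15] are Lipschitz on $L^2$, so Theorem 5.3 applies to them.

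Condition (U) holds under the domination of [6]. It also holds for Brownian $g$-expectations with $f(t,0)=0$ and
$$|f(t,z)-f(t,\bar z)|\le C(1+|z|+|\bar z|)\,|z-\bar z|.$$
Indeed, in that case $\rho_0(\xi)-\rho_0(\eta)$ is the expectation of $\xi-\eta$ under a measure with a BMO Girsanov kernel. Its BMO norm is controlled by $\|\xi\|_\infty$ and $\|\eta\|_\infty$. The reverse Hölder and Muckenhoupt inequalities [12] then give (U).

(ii) Random discontinuous clocks cannot be avoided. Let the filtration be generated by a Brownian motion and by a fair sign $S$, revealed when the Brownian motion first hits $1$, at time $\tau$. Let $\rho$ be the conditional expectation under an equivalent measure that biases $S$. Then (U) and (L) both hold, and $G(S1_{[\tau,\infty)})$ is a nonzero multiple of $1_{[\tau,\infty)}$. The law of $\tau$ has no atom in $[0,T]$, so no deterministic clock carries this drift.

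(iii) In the natural filtration of a discrete random measure $\mu$, with compensator $dC_t\,\phi_t(dx)$, every $M\in\mathcal M$ is the integral of a predictable function $Z$ against the compensated measure. Its bracket is $\|Z_t\|_t^2\,dC_t$, where $\|\cdot\|_t$ is the seminorm in the Lipschitz condition of [1]. Theorem 5.3 then gives a drift $g_t(Z)\,dC_t$ with
$$|g_t(Z)-g_t(\bar Z)|\le L_t\,\|Z_t-\bar Z_t\|_t,\qquad\int_{(0,T]}L_t^2\,dC_t<\infty.$$
This is the condition of [1], with $L_y=0$ and a predictable $L_z$.

**Remark 5.5.** Cash additivity (property 2) cannot be dropped. Let $\psi$ be increasing and bi-Lipschitz, with $\psi(0)=0$, and not locally a difference of convex functions. In a Brownian filtration, $\rho_t(\xi)=\psi(\mathbb E_t\psi^{-1}(\xi))$ satisfies all our other assumptions, including (U) and (L). However, $\psi(W)$ is not a semimartingale [3].

We do not know whether Theorem 5.1 holds under Definition 2.1 alone, without the uniformity in (U). Our results also do not cover vector-valued expectations, for which see [17]. Nor do they cover expectations that fail to be strictly monotone or continuous, such as some of those in [7].
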